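# Polynomial correlation and optimal dimension in the inverse theorem for the Gowers norms

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f:[N]\to\mathbb C$ be 1-bounded with $\|f\|_{U^{s+1}[N]}\ge\delta$. We prove two strengthenings of the Green–Tao–Ziegler inverse theorem. First, $f$ has correlation $\gg_s\delta^{2^{s+1}/(s+2)}$ with a 1-bounded nilsequence whose dimension, complexity and Lipschitz constant are polynomial in $1/\delta$. This correlation is optimal up to a constant. Second, $f$ has polynomial correlation with a 1-bounded nilsequence of dimension $O(\log^{s-1+\eta}(2/\delta))$, for any $\eta>0$, with the other parameters independent of $N$. The exponent $s-1$ is optimal. The best previous correlation bound was quasipolynomial.

## 1. Introduction

Let $s\ge1$ and $0<\delta\le1/2$. Call a tuple $(d,M,K,\varepsilon)$ of positive numbers *admissible* for $(s,\delta)$ if the following holds. For every $N$ and every 1-bounded $f:[N]\to\mathbb C$ with $\|f\|_{U^{s+1}[N]}\ge\delta$, there exist

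- a nilmanifold $G/\Gamma$ of degree at most $s$, dimension at most $d$ and complexity at most $M$,
- a polynomial sequence $g:\mathbb Z\to G$, and
- a 1-bounded $K$-Lipschitz function $F$ on $G/\Gamma$,

such that
$$\big|\mathbb E_{n\in[N]}f(n)\overline{F(g(n)\Gamma)}\big|\ge\varepsilon .$$

### Previous results

The theorem of Green, Tao and Ziegler [GTZ], in its standard polynomial formulation, says that admissible parameters exist. Manners [Ma] obtained
$$d\le\delta^{-O_s(1)},\qquad M,K,\varepsilon^{-1}\le\exp\exp(\delta^{-O_s(1)}).$$
The best result for general $s$ is due to Leng, Sah and Sawhney [LSS], extending Leng's result for $s=3$:
$$d\le\log^{O_s(1)}(2/\delta),\qquad M,K,\varepsilon^{-1}\le\exp\big(\log^{O_s(1)}(2/\delta)\big).$$
For $s=2$, sharper quasipolynomial bounds follow from Raghavan's Freiman–Ruzsa theorem [Ra].

Polynomial correlation was known in *local* inverse theorems [Go, GT08], where the structured function is chosen separately on each of many pieces. Over $\mathbb F_p^n$ it is known for $U^3$ [GGMT] and was recently announced for $U^4$ [U4].

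### New results

**Theorem 1 (polynomial bounds).** There are admissible parameters with
$$d,K\le\delta^{-O_s(1)},\qquad M=O_s(1),\qquad \varepsilon\gg_s\delta^{2^{s+1}/(s+2)} .$$

In particular, the best bound for $\max(d,M,K,\varepsilon^{-1})$ improves from quasipolynomial to polynomial.

**Theorem 2 (optimal dimension exponent).** For every $\eta>0$ there are admissible parameters with
$$d\ll_{s,\eta}\log^{s-1+\eta}(2/\delta),\qquad \varepsilon\ge\delta^{O_{s,\eta}(1)},\qquad M,K=O_{s,\eta,\delta}(1).$$

This improves the dimension and the correlation of [LSS] simultaneously.

**Theorem 3 (sharpness).** If $\delta$ is small in terms of $s$, then all admissible parameters satisfy
$$\text{(a) }\ \varepsilon\le\delta^{2^{s+1}/(s+2)},\qquad \text{(b) }\ d\gg_s\log^{s-1}(1/\delta),\qquad \text{(c) }\ \varepsilon\ll_s d\,\delta^{2^{s+1}/(s+1)} .$$

Thus the correlation in Theorem 1 and the exponent $s-1$ in Theorem 2 are best possible. By (c), the correlation in Theorem 1 requires polynomially large dimension.

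Neither theorem contains that of [LSS]: Theorem 1 has larger dimension, and Theorem 2 gives no explicit bound on $M$ and $K$. We do not obtain polylogarithmic dimension together with polynomial bounds on all three other parameters.

### Methods

Theorem 1 uses [LSS] as a black box. That theorem supplies nilsequences with tiny correlations with the large eigenvectors of a certain operator. We amplify these correlations by a randomised power iteration, in the spirit of Oja's algorithm [Oj].

Theorem 2 rests on Theorem 4.1, which says that an approximate polynomial with values in a real vector space often lies in a subspace of small dimension. In degree one this is a slightly weaker form of the weak polynomial Freiman–Ruzsa theorem over $\mathbb Z$ [GGMT], which we do not use. We apply it to eigenvalues on the cube spaces of Host and Kra [HK].

## 2. Preliminaries

Implied constants may depend on $s$, and in §§4–6 also on $j$ and $\eta$. We write $\operatorname{ret}$ for the nearest-point retraction of $\mathbb C$ onto the closed unit disc. It is 1-Lipschitz.

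### Nilsequences

We follow [GT12, LSS]. The group $G$ is connected, simply connected and nilpotent, with a filtration $G=G_0=G_1\supseteq\dots\supseteq G_{s+1}=\{1\}$ and an adapted Mal'cev basis $X_1,\dots,X_d$. The coordinates $\psi(z)=(t_1,\dots,t_d)$ are defined by $z=\prod_i\exp(t_iX_i)$, and $\Gamma=\psi^{-1}(\mathbb Z^d)$. The *weight* $w_i$ is the largest $w$ with $\exp X_i\in G_w$.

The complexity is at most $M$ if the structure constants of the basis are rationals of height at most $M$. A function $F$ is $K$-Lipschitz for the metric of [GT12] exactly when
$$|F(zx)-F(x)|\le K|\psi(z)|_\infty\qquad(z\in G,\ x\in G/\Gamma).$$

A map $g:\mathbb Z^r\to G$ is polynomial when its $i$th coordinate is a polynomial of degree at most $w_i$ for each $i$. Equivalently, the same holds for the coordinates of $\log g$. These maps form a connected, simply connected nilpotent Lie group $P_r(G)$, and the $\Gamma$-valued ones form a lattice $P_r(\Gamma)$ (see [GT12, §6]).

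For $L\ge2$, say that $F(g(n)\Gamma)$ has *size* at most $L$ if $d\le L$ and $M,K,\|F\|_\infty\le e^L$. It is *1-bounded* if $F$ is. Nilsequences have degree at most $s$ unless stated otherwise, and those of degree $0$ are constants.

We use two results about 1-bounded functions $f$ on $[N]$. By translation they hold on any interval.

**(I)** [LSS, Theorem 1.2]. If $\|f\|_{U^{s+1}[N]}\ge e^{-L}$, then $f$ has correlation at least $\exp(-L^{O(1)})$ with a 1-bounded nilsequence of size $L^{O(1)}$.

**(II)** [LSS, Lemma B.5]. If $f$ has correlation at least $e^{-L}$ with a nilsequence of size at most $L$, then $\|f\|_{U^{s+1}[N]}\ge\exp(-L^{O(1)})$. This is trivial for $s=0$.

### Three lemmas

The first lemma is known (see [ET]).

**Lemma 2.1.** Let $Z$ be a finite abelian group and $q=2^k/(k+1)$. For nonnegative functions $\phi_\omega$ on $Z$,
$$\mathbb E_{x\in Z,\,h\in Z^k}\prod_{\omega\in\{0,1\}^k}\phi_\omega(x+\omega\cdot h)\le\prod_\omega\|\phi_\omega\|_q .$$
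In particular, $\|u\|_{U^{s+1}[N]}\ll\|u\|_{L^p[N]}$ with $p=2^{s+1}/(s+2)$.

*Proof.* A *star* is a vertex of the cube together with its $k$ neighbours. The points $x+\omega\cdot h$ in a star are independent and uniform, and each vertex lies in $k+1$ stars. Write the integrand as the product over all $2^k$ stars of $\prod_{\omega\in\text{star}}\phi_\omega^{1/(k+1)}$, and apply Hölder's inequality. ∎

**Lemma 2.2.** Let $\chi_1,\dots,\chi_m$ be 1-bounded nilsequences of size at most $L$, and let $h\in\mathbb Z^r$, where $m,r\le L$. Let $\Phi$ be a function on the unit polydisc which is bounded by $e^L$ and $e^L$-Lipschitz for the supremum norm. Then
$$n\mapsto\Phi\big((\chi_i(n+a\cdot h))_{i\le m,\ a\in\{0,1\}^r}\big)$$
is a nilsequence of size $L^{O(1)}$.

*Proof.* Consider one nilsequence $F(g(n)\Gamma)$. Filter $P_r(G)$ by the subgroups of $G_w$-valued maps. The elements $\binom a\alpha X_i$ with $|\alpha|\le w_i$, ordered by $i$, form an adapted Mal'cev basis for $P_r(G)/P_r(\Gamma)$. The dimension is at most $d(r+1)^s$. The complexity is $O(M)$, because a product of two binomial polynomials of bounded degree is a combination of binomial polynomials with bounded integer coefficients.

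The sequence $n\mapsto(a\mapsto g(n+a\cdot h))$ is polynomial for this filtration. Evaluation at $a\in\{0,1\}^r$ is a homomorphism taking $P_r(\Gamma)$ to $\Gamma$, and $|\psi(z(a))|_\infty\le(r+1)^s|\psi(z)|_\infty$. So all $2^r$ shifts of the nilsequence are $(r+1)^sK$-Lipschitz functions of one orbit. Take the product of the $m$ resulting nilmanifolds and compose with $\Phi$. ∎

**Lemma 2.3.** A 1-bounded nilsequence of size at most $L$ can be written as a 1-bounded nilsequence with $d,K\le L^{O(1)}$ and $M=O(1)$.

*Proof.* On a group with a Mal'cev basis, and on its nilmanifold, put
$$\|z\|=\inf\Big\{\sum_i|V_i|_\infty:\ z=e^{V_1}\cdots e^{V_l}\Big\},\qquad \rho(x,y)=\inf\{\|z\|:y=zx\}.$$
Then $\|z\|\le(\dim G)|\psi(z)|_\infty$. Also a $K$-Lipschitz function is $K$-Lipschitz for $\rho$, because $\psi(e^{tV})=tV+O_V(t^2)$.

*Step 1: lift to a free group.* Let $b=b(s)$ clear the denominators of the Baker–Campbell–Hausdorff (BCH) formula up to order $s$. If an adapted basis has structure constants in $b\mathbb Z$, then the exponential of its integer span is a lattice, and the basis is a Mal'cev basis for that lattice.

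Choose an integer $q\le bM^{d^3}$ such that the basis $(qX_i)$ has this property. The exponential of its integer span is then contained in $\Gamma$.

Let $\mathfrak f$ be the free Lie algebra on generators $Y_i$ of weights $w_i$, modulo brackets of weight greater than $s$. Give it the basis consisting of $b$ times a Hall basis, ordered by weight. The structure constants lie in $b\mathbb Z$. They are $O(1)$, since each bracket involves at most $s$ generators. We obtain a nilmanifold $Y$ of dimension $L^{O(1)}$ and complexity $O(1)$.

The homomorphism $Y_i\mapsto qX_i$ has operator norm at most $\exp(L^{O(1)})$ and induces a map $Y\to G/\Gamma$. The sequence $g(n)=\exp(\sum p_i(n)X_i)$ lifts to $\tilde g(n)=\exp(\sum p_i(n)Y_i/q)$. The pullback $\tilde F$ of $F$ is $2^J$-Lipschitz for $\rho$, for some integer $J\le L^{O(1)}$.

*Step 2: dilate.* Let $D$ be the automorphism that multiplies the weight $w$ part of $\mathfrak f$ by $2^w$. It maps the lattice into itself, so it acts on $Y$. Moreover $2\|z\|\le\|Dz\|\le2^s\|z\|$.

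We have $|[V,W]|_\infty\le L^{O(1)}|V|_\infty|W|_\infty$. By BCH and induction on the number of factors, there is $r_0\ge L^{-O(1)}$ such that $\|z\|\le r_0$ implies $|\log z|_\infty\le2\|z\|<1$. If such a $z$ fixes a point of $Y$, then $z=1$. Indeed, $z$ is conjugate to a lattice element, so a nonzero component of $\log z$ of lowest weight would be an integer vector.

Put $r_1=r_0/(1+2^s)$. Suppose that $D^iy=z_iD^ix$ with $\|z_i\|\le r\le r_1$ for $0\le i\le J$. Then $z_{i+1}^{-1}D(z_i)$ fixes a point, so $z_{i+1}=D(z_i)$. Hence $\|z_0\|\le2^{-J}r$, and so $|\tilde F(x)-\tilde F(y)|\le r$. Since $|\tilde F|\le1$, we conclude that for all $x,y$,
$$|\tilde F(x)-\tilde F(y)|\le(2/r_1)\max_{i\le J}\rho(D^ix,D^iy).$$

Thus $\tilde F(x)$ is an $L^{O(1)}$-Lipschitz function of $(x,Dx,\dots,D^Jx)\in Y^{J+1}$. Extend its real and imaginary parts to $Y^{J+1}$ by McShane's theorem, and compose with $\operatorname{ret}$. The required polynomial sequence is $(D^i\tilde g(n))_{i\le J}$. ∎

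## 3. Proof of Theorem 1

**Proposition 3.1.** Let $s\ge0$. If $f$ is 1-bounded and $\|f\|_{U^{s+1}[N]}\ge\delta$, then $f$ has correlation at least $\delta^{O(1)}$ with a 1-bounded nilsequence of size $\delta^{-O(1)}$.

*Proof.* For $s=0$ take a constant. Let $s\ge1$, assume the result for $s-1$, and extend $f$ by zero.

**Step 1: an operator.** We have
$$\sum_{|h|<N}\|f(\cdot+h)\bar f\|_{U^s[N]}^{2^s}\gg\delta^{2^{s+1}}N .$$
By induction there are 1-bounded nilsequences $\chi_h$ of degree at most $s-1$ and size $\delta^{-O(1)}$, some possibly zero, with
$$\operatorname{Re}\sum_{|h|<N}\sum_n\chi_h(n)f(n+h)\overline{f(n)}\ge\delta^{O(1)}N^2 .$$

Let $I=\{-N+1,\dots,2N\}$ and $\langle u,v\rangle=\mathbb E_{n\in I}u(n)\overline{v(n)}$. Fix a Lipschitz function $\mathbb R/\mathbb Z\to[0,1]$ that equals $1$ on $[0,\frac1{10}]$ and vanishes outside $(-\frac1{10},\frac2{10})$. Let $\zeta(n)$ be its value at $n/(10N)$. For $|h|<N$ put
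$$c_h(n)=\tfrac12\zeta(n)\zeta(n+h)\big(\chi_h(n)+\overline{\chi_{-h}(n+h)}\big).$$
This is a 1-bounded nilsequence of size $\delta^{-O(1)}$, and
$$c_h(n)=0\quad\text{if }n\in I\text{ and }n+h\notin I.\tag{3.1}$$

Define operators on $L^2(I)$ by $S_hv(n)=c_h(n)v(n+h)$ and $S=\mathbb E_{|h|<N}S_h$. Then $S$ is self-adjoint, and for some $\tau=\delta^{O(1)}$,
$$\|S_h\|\le1,\qquad\|S\|_{\rm HS}^2\le3,\qquad\|Sv\|_\infty\le3\|v\|_2,\qquad\langle Sf,f\rangle\ge4\tau .$$

Let $(\phi_i)$ be an orthonormal eigenbasis, with eigenvalues $|\lambda_1|\ge|\lambda_2|\ge\cdots$. Let $k$ be the number of $i$ with $|\lambda_i|\ge\tau$, so $1\le k\le3\tau^{-2}$. Put $E=\operatorname{span}(\phi_1,\dots,\phi_k)$.

**Step 2: starting vectors.** We claim that there is $\epsilon_0=\exp(-\delta^{-O(1)})$ such that every unit vector $\phi\in E$ satisfies $|\langle\phi,\beta\rangle|\ge\epsilon_0$ for some 1-bounded nilsequence $\beta$ of size $\delta^{-O(1)}$.

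Write $\phi=Su$ and $u=Su'$ with $u,u'\in E$. Then $\|\phi\|_\infty,\|u\|_\infty\le3\tau^{-2}$. Extend $\phi$ and $u$ by zero. Since $\langle Su,\phi\rangle=1$, there are $\gg\tau^4N$ values of $h$ for which $(\zeta u)(\cdot+h)\overline{\zeta\phi}$ has correlation at least $1/2$ with a nilsequence of degree at most $s-1$ and size $\delta^{-O(1)}$. By (II) and the Gowers–Cauchy–Schwarz inequality,
$$\exp(-\delta^{-O(1)})\le\mathbb E_{|h|<N}\big\|(\zeta u)(\cdot+h)\overline{\zeta\phi}\big\|_{U^s(I)}^{2^s}\ll\|\zeta u\|_{U^{s+1}(I)}^{2^s}\|\zeta\phi\|_{U^{s+1}(I)}^{2^s}.$$
Apply (I) to $\tau^2\zeta\phi/3$, and multiply the resulting nilsequence by $\zeta$. This proves the claim.

Choose $\beta_1,\dots,\beta_k$ successively, each time applying the claim to a unit vector of $E$ orthogonal to the earlier choices. The projection of $\beta_i$ to $E$ is at distance at least $\epsilon_0$ from the span of the earlier projections.

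For a $k$-tuple $\mathbf u$ of vectors put
$$A(\mathbf u)=|\det(\langle u_i,\phi_j\rangle)_{i,j\le k}|^2,\qquad B(\mathbf u)=\det(\langle u_i,u_j\rangle)_{i,j\le k}.$$
Then $A\le B\le\prod\|u_i\|_2^2$. If $\mathbf u$ is a basis of $V$, the ratio $\Theta(V)=A/B\le1$ depends only on $V$. We have $A(\beta_1,\dots,\beta_k)\ge\epsilon_0^{2k}$, so $V_0=\operatorname{span}(\beta_i)$ satisfies $\Theta(V_0)\ge\epsilon_0^{2k}$.

**Step 3: the iteration.** Let $V$ be a $k$-dimensional space with $\Theta(V)\ge\epsilon_0^{2k}$. Choose an orthonormal basis $v_1,\dots,v_k$ of right singular vectors of $S|_V$, with $\sigma_i=\|Sv_i\|_2$ nonincreasing. By the min–max principle, $\sigma_i\le|\lambda_i|$. We stop if
$$\sum_{i\le k}\sigma_i^2\ge\sum_{i\le k}\lambda_i^2-\tau^2 .\tag{3.2}$$

Otherwise let $T=\lceil2k\tau^{-4}\rceil$. Choose $kT$ independent uniform shifts $|h_{il}|<N$, and put
$$u_i=\frac1T\sum_{l\le T}S_{h_{il}}v_i .$$
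The $u_i$ are independent, with $\|u_i\|_2\le1$, $\mathbb Eu_i=Sv_i$ and $\mathbb E\|u_i\|_2^2\le\sigma_i^2+1/T$.

Put $m=\prod_{i\le k}\lambda_i^2$. Multilinearity of the determinant and Jensen's inequality give
$$\mathbb EA(\mathbf u)\ge|\det(\langle Sv_i,\phi_j\rangle)|^2=m\,\Theta(V).$$
Next use $x\le e^{x-1}$, the bound $1-\sigma_i^2/\lambda_i^2\ge\lambda_i^2-\sigma_i^2$, and the failure of (3.2). They give
$$\frac{\mathbb EB(\mathbf u)}m\le\prod_{i\le k}\frac{\sigma_i^2+1/T}{\lambda_i^2}\le\exp\Big(-\tau^2+\frac k{T\tau^2}\Big)\le e^{-\tau^2/2}.$$
Comparing expectations, some choice of shifts satisfies
$$\frac{A(\mathbf u)}{m\,\Theta(V)}\ge e^{\tau^2/4}\,\frac{B(\mathbf u)}m+\big(1-e^{-\tau^2/4}\big).$$
Replace $V$ by $V'=\operatorname{span}(u_i)$. Then
$$\Theta(V')\ge e^{\tau^2/4}\Theta(V),\qquad B(\mathbf u)\ge A(\mathbf u)\ge\kappa:=\big(1-e^{-\tau^2/4}\big)(\tau\epsilon_0)^{2k}.$$
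Since $\Theta\le1$, the iteration starting from $V_0$ stops after $t\le\delta^{-O(1)}$ steps. Call the final space $V$.

**Step 4: unit vectors of $V$ are nilsequences.** If $\|u_i\|_2\le1$ and $B(\mathbf u)\ge\kappa$, then each $u_i$ is at distance at least $\kappa^{1/2}$ from the span of the others. So every unit vector in their span has coefficients of modulus at most $\kappa^{-1/2}$. This applies at every step, and also to $(\beta_i)$.

By induction, a unit vector of $V$ is a linear combination of functions $S_{h_t}\cdots S_{h_1}\beta_i$, where $h_l$ is one of the shifts chosen at step $l$. The moduli of the coefficients sum to at most $(k\kappa^{-1/2})^{t+1}\le\exp(\delta^{-O(1)})$. By (3.1), such a function agrees on $I$ with
$$c_{h_t}(n)\,c_{h_{t-1}}(n+h_t)\cdots\beta_i(n+h_t+\dots+h_1).$$
Altogether at most $ktT+k$ nilsequences occur, shifted by subset sums of a list of $ktT$ integers. By Lemma 2.2, every unit vector of $V$ is the restriction of a nilsequence of size $\delta^{-O(1)}$.

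**Step 5: $f$ correlates with $V$.** Let $\Pi$ be the orthogonal projection onto $V$, and put $a_i=\|\Pi\phi_i\|_2^2$. Then $\sum_ia_i=k$ and $\sum_i\lambda_i^2a_i=\sum_{i\le k}\sigma_i^2$. Also $\sum_{i>k}\lambda_i^2a_i\le\tau^2\sum_{i\le k}(1-a_i)$. Hence (3.2) gives
$$\sum_{i\le k}(\lambda_i^2-\tau^2)(1-a_i)\le\tau^2 .$$
If $u\perp V$, then $|\langle u,\phi_i\rangle|^2\le(1-a_i)\|u\|_2^2$, and so
$$\|Su\|_2^2\le\tau^2\|u\|_2^2+\sum_{i\le k}(\lambda_i^2-\tau^2)|\langle u,\phi_i\rangle|^2\le2\tau^2\|u\|_2^2 .$$
Since $\|Sf\|_2\ge4\tau$, it follows that $\|\Pi f\|_2\ge2\tau$.

Put $v=\Pi f/\|\Pi f\|_2$ and $\chi=\operatorname{ret}(\tau v)$. Then $|\tau v-\chi|\le\tau^2|v|^2$, so $|\langle f,\chi\rangle|\ge2\tau^2-\tau^2=\tau^2$. By Step 4, $\chi$ is the required nilsequence. ∎

*Proof of Theorem 1.* We use a boosting argument as in [TTV], with inner products now on $[N]$. Let $p=2^{s+1}/(s+2)$. By Lemma 2.1 there is $a\asymp\delta^p$ such that every 1-bounded $u$ with $\|u\|_{U^{s+1}[N]}\ge\delta/2$ has $\|u\|_1\ge a$. Put $\theta(z)=\operatorname{ret}(4z/a)$, so that $z\overline{\theta(z)}\ge|z|-a/4$.

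Start with $u=0$ and repeat the following.

1. If $\|f-u\|_{U^{s+1}[N]}\ge\delta/2$, obtain $\chi$ by applying Proposition 3.1 to $(f-u)/2$.
2. Otherwise, if $\operatorname{Re}\langle f-u,\theta(u)\rangle\le-a/4$, take $\chi=-\theta(u)$.
3. If neither holds, stop.

After adjusting a phase in case 1, both cases give $\operatorname{Re}\langle f-u,\chi\rangle\ge\gamma$ for a fixed $\gamma=\delta^{O(1)}$. Replace $u$ by $\operatorname{ret}(u+\gamma\chi)$. This decreases $\|f-u\|_2^2$ by at least $\gamma^2$, so there are at most $\gamma^{-2}$ steps.

At the end $\|u\|_{U^{s+1}[N]}\ge\delta/2$. Therefore
$$\operatorname{Re}\langle f,\theta(u)\rangle\ge\|u\|_1-a/2\ge a/2 .$$
The sequence $\theta(u)$ is a 1-bounded function of at most $\gamma^{-2}$ nilsequences from case 1, with Lipschitz constant at most $(2+4/a)^{\gamma^{-2}+1}$. By Lemma 2.2 it has size $\delta^{-O(1)}$. Lemma 2.3 completes the proof. ∎

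## 4. Approximate polynomials lie in small subspaces

**Theorem 4.1.** For $j\ge1$ and $\eta>0$ there is $k=k(j,\eta)$ with the following property. Let $Z$ be a finite abelian group, and let $\xi$ map a set $E\subseteq Z$ to a real vector space. Call a cube $(x_\omega)=(x+\omega\cdot h)_{\omega\in\{0,1\}^k}$ *good* if it lies in $E$ and $\omega\mapsto\xi(x_\omega)$ is a polynomial of degree at most $j$.

If a proportion $\alpha>0$ of the cubes are good, then there is a subspace $W$ with $\dim W\ll\log^{j+\eta}(2/\alpha)$ such that $\xi(x)\in W$ for at least $\alpha|Z|$ points $x\in E$.

*Proof.* Put $\theta=9^{-j}/2$ and $R=2(k+1)^{j/2}$. Let $P$ be a real polynomial of degree at most $j$ on $\{0,1\}^k$. Its Walsh expansion has at most $(k+1)^j$ terms, so $|P(0)|\le(k+1)^{j/2}\|P\|_2$. Bonami's inequality $\mathbb EP^4\le9^j(\mathbb EP^2)^2$ [OD, Chapter 9] and the Paley–Zygmund inequality then give
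$$|P(\omega)|\ge|P(0)|/R\quad\text{for at least }\theta2^k\text{ vertices }\omega.\tag{4.1}$$
Put $\kappa=(k+1)/2$ and $\rho=\theta\kappa/2$. Fix $k$ so large that $\theta2^k\ge2$, $\rho\ge2$ and $R\le\rho^{(j+\eta)/2}$.

**An extremal weight.** Let $p=2^k/\kappa$, which is twice the exponent in Lemma 2.1. Among functions $\phi\ge0$ on $Z$ with $\mathbb E\phi^p=1$, choose one that maximises
$$\Lambda(\phi)=\mathbb E_{x,h}1_{\rm good}\prod_\omega\phi(x_\omega).$$
Then $\Lambda(\phi)\ge\Lambda(1)=\alpha$. Let $\nu$ be the probability measure on cubes proportional to this integrand, and put $\mu(x)=\phi(x)^p/|Z|$.

By reflection symmetry, all vertices have the same law under $\nu$. The first-order condition for the perturbations $\phi(1+tu)$ says that this law is $\mu$. In particular $\operatorname{supp}\mu\subseteq E$.

Let $\sigma$ be the density of this support. Lemma 2.1 and Cauchy–Schwarz give $\alpha\le\|\phi\|_{p/2}^{2^k}\le\sigma^\kappa\le\sigma$. It therefore suffices to bound the dimension $m$ of $W=\operatorname{span}\xi(\operatorname{supp}\mu)$. We may assume $m\ge1$.

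By maximality, every $u\ge0$ satisfies
$$\mathbb E_\nu\prod_\omega u(x_\omega)\le\|u\|_{L^p(\mu)}^{2^k}.$$
Given a set $B$ with $\mu(B)>0$, take $u=\mu(B)^{-1/p}$ on $B$ and $u=1$ elsewhere. This gives
$$\nu(\text{at least }\theta2^k\text{ vertices lie in }B)\le\big(2\mu(B)^\theta\big)^\kappa .\tag{4.2}$$
The same bound is trivial if $\mu(B)=0$.

**Tail bounds.** Give $W$ the inner product for which $\mathbb E_\mu\langle v,\xi\rangle^2=|v|^2$ for all $v\in W$. For a unit vector $v$, put $\beta(t)=\mu(|\langle v,\xi\rangle|>t)$. By (4.1) and (4.2),
$$\beta(Rt)\le\big(2\beta(t)^\theta\big)^\kappa .$$
Hence $\beta(Rt)\le\beta(t)^\rho$ whenever $\beta(t)\le2^{-2/\theta}$. By Chebyshev's inequality this condition holds at $t_0=2^{1/\theta}$. Iterating gives $\beta(R^it_0)\le\exp(-\rho^i)$. Consequently, uniformly in $v$,
$$\beta(t)\ll\exp\big(-c\,t^{2/(j+\eta)}\big).\tag{4.3}$$

**The dimension.** We have $\mathbb E_\mu|\xi|^2=m$. Applying (4.3) to an orthonormal basis gives $\mathbb E_\mu|\xi|^4\ll m^2$. By Paley–Zygmund, $\mu(|\xi|^2\ge m/2)\gg1$.

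Let $\mathcal B$ be the set of pairs $(x,y)$ in $\operatorname{supp}\mu$ with $\xi(x)\ne0$ and
$$\Big|\Big\langle\frac{\xi(x)}{|\xi(x)|},\xi(y)\Big\rangle\Big|\ge\frac{\sqrt{m/2}}R .$$
Apply (4.1) to $P(\omega)=\langle\xi(x_0),\xi(x_\omega)\rangle$ and use the pigeonhole principle. We find a fixed $\omega\ne0$ with $\nu((x_0,x_\omega)\in\mathcal B)\gg1$.

For a uniformly random cube, $x_0$ and $x_\omega$ are independent and uniform. By Cauchy–Schwarz,
$$\alpha\ll\big(\mathbb E_{x,y}1_{\mathcal B}(x,y)\phi(x)^2\phi(y)^2\big)^{1/2}\Big(\mathbb E\prod_{\omega'\ne0,\omega}\phi(x_{\omega'})^2\Big)^{1/2}.$$
The second factor is at most $1$ by Lemma 2.1. Since $p\ge2$, the first is at most $(\mu\times\mu)(\mathcal B)^{1/p}$. By (4.3) this is $\ll\exp(-c'm^{1/(j+\eta)})$. The bound on $m$ follows. ∎

A *Freiman homomorphism* is a map $\xi$ such that $\xi(a)+\xi(b)=\xi(c)+\xi(d)$ whenever $a+b=c+d$ in its domain.

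**Corollary 4.2.** Let $E\subseteq Z^j$ have density at least $\alpha$, where $0<\alpha\le1/2$. Let $\xi$ map $E$ to a real vector space, and suppose that $\xi$ is a Freiman homomorphism in each variable when the others are fixed. Then some subspace of dimension $O(\log^{j+\eta}(2/\alpha))$ contains $\xi(x)$ for at least $\alpha^{O(1)}|Z|^j$ points $x\in E$.

*Proof.* Take independent random $k$-cubes $(x^1_\omega),\dots,(x^j_\omega)$ in $Z$. Apply $\|1_A\|_{U^k}\ge\mathbb E1_A$ and Jensen's inequality in each variable in turn. With probability at least $\alpha^{2^{kj}}$, all the points $(x^1_{\omega_1},\dots,x^j_{\omega_j})$ lie in $E$.

On such a grid, $\xi$ is affine in each $\omega_i\in\{0,1\}^k$. So the diagonal $\omega_1=\dots=\omega_j$ is a good cube in $Z^j$. Apply Theorem 4.1. ∎

We also need a standard refinement from [Go, GT08].

**Lemma 4.3.** Let $\xi$ map $A\subseteq[N]^r$ to a real vector space, and let $0<\alpha\le1/2$. If the graph of $\xi$ contains at least $\alpha N^{3r}$ additive quadruples, then $\xi$ is a Freiman homomorphism on a subset of size at least $\alpha^{O(1)}N^r$.

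*Proof.* The Balog–Szemerédi–Gowers theorem and Plünnecke's inequality [TV] give a subset $Y$ of the graph with $|Y|\ge\alpha^{O(1)}N^r$ and $|3Y-2Y|\le\alpha^{-O(1)}|Y|$. Let $D=\{v:(0,v)\in2Y-2Y\}$. Since $Y$ is a graph, $|D||Y|\le|3Y-2Y|$.

By random choice there are $O(\log(1/\alpha))$ real linear functionals $\ell_i$ such that each nonzero $v\in D$ has $\|\ell_i(v)\|_{\mathbb R/\mathbb Z}\ge1/4$ for some $i$. Partition $Y$ according to which tenth of $\mathbb R/\mathbb Z$ contains each $\ell_i(\xi(x))$. The largest class has the required properties. ∎

## 5. Reducing the dimension of a nilmanifold

Let $X=G/\Gamma$ be a filtered nilmanifold. No implied constant in this section depends on $X$.

### Cube spaces

Let $P'_r\subseteq P_r(G)$ consist of the maps whose logarithm has $i$th coordinate of degree at most $w_i-1$. This is a normal rational subgroup containing the constant maps. Shifts do not change top-degree coefficients, so $g(\cdot+t)g^{-1}\in P_r'$ for all $g\in P_r(G)$ and $t\in\mathbb Z^r$.

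Let $G^{[j]}$ and $Q^{[j]}$ be the restrictions of $P_j(G)$ and $P'_j$ to $\{0,1\}^j$. Thus $G^{[j]}$ is the Host–Kra cube group. Let $X^{[j]}\subseteq X^{\{0,1\}^j}$ be its nilmanifold, with Haar measure $\mu_j$.

The $Q^{[j]}$-orbit of $c\in X^{[j]}$ is compact and has a unique invariant probability measure $m_c$. By normality, $m_{ac}=a_*m_c$ for $a\in G^{[j]}$, so $m_c$ depends continuously on $c$. Splitting off the last variable gives $G^{[j+1]}=\{(a,ba):a\in G^{[j]},\,b\in Q^{[j]}\}$. Uniqueness of Haar measure therefore gives
$$\mu_j=\int m_c\,d\mu_j(c),\qquad\mu_{j+1}=\int m_c\times m_c\,d\mu_j(c).\tag{5.1}$$
The group $G$ acts diagonally and preserves all these measures. For a real function $F$ on $X$, write $F^{[j]}(c)=\prod_\omega F(c_\omega)$.

### Eigenfunctions

Let $H$ be a connected normal subgroup of $G$, with Lie algebra $\mathfrak h$. Suppose $G$ acts continuously on a compact metric space and preserves a probability measure. For $\xi\in\mathfrak h^*$, let $\Pi_\xi$ be the orthogonal projection onto
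$$\mathcal H_\xi=\{u\in L^2:\ u(e^V\cdot)=e^{i\xi(V)}u\ \text{ for all }V\in\mathfrak h\}.$$
Write $\mathsf E_H=\Pi_0$. We need three facts.

**(i)** By the mean ergodic theorem, a nonzero $\Pi_\xi$ is the strong limit of twisted averages over a Følner sequence in $H$. Hence these projections preserve 1-boundedness and commute with pullback by equivariant measure-preserving maps. They can also be computed separately on each measure in (5.1).

**(ii)** If $\mathcal H_\xi\ne0$, then $\xi$ is $\operatorname{Ad}(G)$-invariant. Indeed, the connected group $G$ continuously permutes the countably many such $\xi$.

**(iii)** We have $\|\mathsf E_H(u\otimes\bar u)\|_2^2=\sum_\xi\|\Pi_\xi u\|_2^4$. To see this, identify invariant functions on the product space with Hilbert–Schmidt operators commuting with $H$. The self-adjoint ones have finite-dimensional invariant eigenspaces for their nonzero eigenvalues. These eigenspaces split into characters, because $H$ is connected and nilpotent. So the invariant subspace is $\bigoplus_\xi\mathcal H_\xi\otimes\overline{\mathcal H_\xi}$.

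### The main step

Fix a continuous $F:X\to[-1,1]$, and put
$$\mathcal N_j(H)=\|\mathsf E_HF^{[j]}\|^2_{L^2(\mu_j)}.$$

**Lemma 5.1.** Let $j\ge0$ and $0<\gamma\le1/2$. If $\mathcal N_{j+1}(H)\ge\gamma$, then $G$ has a connected normal subgroup $H'\subseteq H$ with
$$\dim(H/H')\ll\log^{j+\eta}(2/\gamma),\qquad\mathcal N_j(H')\ge\gamma^{O(1)} .$$

*Proof.* Put $b(c)=\sum_\xi\|\Pi_\xi F^{[j]}\|^4_{L^2(m_c)}$. By (5.1), (i) and (iii), this is a measurable $Q^{[j]}$-invariant function, and
$$\int b\,d\mu_j\ge\gamma,\qquad b(c)\le\max_\xi\|\Pi_\xi F^{[j]}\|^2_{L^2(m_c)}\le1 .\tag{5.2}$$
If $j=0$, then $m_c=\mu_0$. Take $H'=\exp\ker\xi$ for a maximising $\xi$, which is normal by (ii). From now on let $j\ge1$ and $r=2j+1$.

**Step 1: a generic polynomial map.** Regard points of $\Omega=P_r(G)/P_r(\Gamma)$ as maps $x:\mathbb Z^r\to X$. Let $m_x$ be the invariant probability measure on $P'_rx$. It is preserved by the shifts $T^t$, $t\in\mathbb Z^r$, and by $G$. These two actions commute.

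For $h\in(\mathbb Z^r)^j$ put $c_h(x)=(x(\omega\cdot h))_\omega\in X^{[j]}$. If $h_1,\dots,h_j$ are linearly independent, then the corresponding restriction maps $P_r(G)\to G^{[j]}$ and $P'_r\to Q^{[j]}$ are onto. Hence $c_h$ sends Haar measure to $\mu_j$ and sends $m_x$ to $m_{c_h(x)}$.

Suppose that the $2j$ vectors in $h,h'$ are linearly independent, and choose $t\in\mathbb Z^r$ outside their span. Restriction to the points $\omega\cdot h$ and $t+\omega\cdot h'$ maps $P_r(G)$ onto $G^{[j]}\times G^{[j]}$. Indeed, in coordinates $(y,y',\tau)$ relative to $(h,h',t)$, two polynomials $p_1,p_2$ of degree at most $w$, where $w\ge1$, have the common extension
$$p_1(y)+p_2(y')-\tau p_1(0)-(1-\tau)p_2(0).$$

Let $a$ be a bounded measurable $Q^{[j]}$-invariant function. Then $a(c_{h'}(x))=a(c_{h'}(T^tx))$. So $a(c_h(x))$ and $a(c_{h'}(x))$ are independent for Haar-random $x$. A variance calculation gives
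$$\mathbb E_{h\in([N]^r)^j}\,a(c_h(x))\longrightarrow\int a\,d\mu_j\tag{5.3}$$
in $L^2(\Omega)$ as $N\to\infty$. By separability and diagonalisation, we can fix one point $x$ and a sequence of $N$ along which (5.3) holds for $a=b$ and for all continuous invariant $a$.

**Step 2: additive structure of the eigenvalues.** Work in $L^2(m_x)$ and write $F_h=F^{[j]}\circ c_h$. For large $N$, (5.2) and (5.3) give a set $E\subseteq([N]^r)^j$ of linearly independent tuples, of density at least $\gamma/4$, and functionals $\xi(h)\in\mathfrak h^*$ with
$$\|\Pi_{\xi(h)}F_h\|_2^2\ge\gamma/2\qquad(h\in E).$$

We use the Cauchy–Schwarz argument of Gowers [Go]. Fix all components of $h$ except $h_i=t$. Let $A$ be any set of at least $\alpha N^r$ values of $t$ for which $h\in E$. We have $F_h=u\cdot(u\circ T^t)$, where $u$ is real, 1-bounded and independent of $t$. Put $v_t=\Pi_{\xi(h)}F_h$ for $t\in A$, and $v_t=0$ otherwise. The $v_t$ are 1-bounded, and
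$$\int\sum_{n\in[N]^r}\sum_{l\in[2N]^r}u(T^ny)\,u(T^ly)\,v_{l-n}(T^ny)\,dm_x(y)\ge\tfrac12\alpha\gamma N^{2r}.$$
Two applications of Cauchy–Schwarz give
$$\sum_{n,n',l,l'}\int v_{l-n}(T^ny)\,\overline{v_{l'-n}(T^ny)\,v_{l-n'}(T^{n'}y)}\,v_{l'-n'}(T^{n'}y)\,dm_x(y)\gg(\alpha\gamma)^4N^{4r}.$$
The shifts commute with $H$, so each integrand is an eigenfunction of $H$. Its integral vanishes unless the alternating sum of the four eigenvalues is zero. Each quadruple of indices arises at most $N^r$ times. Thus the graph of $\xi$ on $A$ has $\gg(\alpha\gamma)^4N^{3r}$ additive quadruples.

This holds for every such $A$. So for $i=1,\dots,j$ in turn, we may apply Lemma 4.3 on each line in direction $i$ on which the current set has at least half its average density. We obtain a subset of $E$, of density at least $\gamma^{O(1)}$, on which $\xi$ is a Freiman homomorphism in each variable.

Embed $[N]^r$ in $(\mathbb Z/2N\mathbb Z)^r$ and apply Corollary 4.2. We get a space $W_N$ of dimension $O(\log^{j+\eta}(2/\gamma))$ containing $\xi(h)$ for a proportion at least $\gamma^{O(1)}$ of all $h$. We may take $W_N$ to be spanned by values of $\xi$. By (ii), its annihilator $\mathfrak h_N\subseteq\mathfrak h$ is an ideal of $\mathfrak g$. Eigenfunctions with eigenvalue in $W_N$ are invariant under $H_N=\exp\mathfrak h_N$, so
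$$\mathbb E_{h\in([N]^r)^j}\|\mathsf E_{H_N}F^{[j]}\|^2_{L^2(m_{c_h(x)})}\ge\gamma^{O(1)}.\tag{5.4}$$

**Step 3: passing to the limit.** Along a subsequence, $\mathfrak h_N$ converges in a Grassmannian to an ideal $\mathfrak h'$. Put $H'=\exp\mathfrak h'$.

Let $\Phi$ be a finite convex combination of translates of $F^{[j]}$ by elements of $H'$. Approximate those elements by elements of $H_N$. Since $F$ is continuous,
$$\|\mathsf E_{H_N}F^{[j]}\|_{L^2(m_c)}\le\|\Phi\|_{L^2(m_c)}+o(1)$$
uniformly in $c$. Combine this with (5.4), and apply (5.3) to the continuous function $a(c)=\|\Phi\|^2_{L^2(m_c)}$. We get $\|\Phi\|^2_{L^2(\mu_j)}\ge\gamma^{O(1)}$. By the mean ergodic theorem, $\mathsf E_{H'}F^{[j]}$ is a limit of such $\Phi$. Hence $\mathcal N_j(H')\ge\gamma^{O(1)}$. ∎

**Proposition 5.2.** Let $F:X\to[-1,1]$ be measurable, with $\int F^{[s+1]}d\mu_{s+1}\ge\gamma$, where $0<\gamma\le1/2$. Then $G$ has a connected normal subgroup $H$ with
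$$\dim(G/H)\ll\log^{s-1+\eta}(2/\gamma),\qquad\|\mathsf E_HF\|_2\ge\gamma^{O(1)}.$$

*Proof.* By approximating $F$ in $L^2$ to within a large power of $\gamma$, we may assume it is continuous. By (5.1),
$$\mathcal N_s(G)\ge\int\Big(\int F^{[s]}dm_c\Big)^2d\mu_s(c)=\int F^{[s+1]}d\mu_{s+1}.$$
Apply Lemma 5.1 successively with $j=s-1,\dots,0$. ∎

## 6. Proof of Theorem 2

We use the regularity and counting lemmas of Green and Tao [GT10]. A *virtual nilsequence* of complexity at most $M_0$ has the form
$$u(n)=F(g(n)\Gamma,\ n\bmod q,\ n/N).$$
Here $M_0$ bounds $q$, the dimension and complexity of $G/\Gamma$, and the Lipschitz norm of $F$. The notion of $(A,N)$-irrationality, which becomes stronger as $A$ grows, enters only through the following two statements.

**Regularity lemma** (rescaled to $[-1,1]$). Given $\epsilon>0$ and a growth function $\mathcal F$, every $f:[N]\to[-1,1]$ can be written as $u+f_{\rm sml}+f_{\rm unf}$, with the following properties for some $M_0=O_{s,\epsilon,\mathcal F}(1)$.

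- The function $u$ is a $[-1,1]$-valued $(\mathcal F(M_0),N)$-irrational virtual nilsequence of degree at most $s$ and complexity at most $M_0$.
- The two errors are bounded by $2$, with $\|f_{\rm sml}\|_2\le\epsilon$ and $\|f_{\rm unf}\|_{U^{s+1}[N]}\le1/\mathcal F(M_0)$.

**Counting lemma for cubes.** Fix $X$, $j$ and $q$. Let $g$ be $(A,N)$-irrational, and let $\Phi$ have bounded Lipschitz norm. Let $(n,h)$ range over a residue class modulo $q$ in a convex set $P\subseteq[-N,N]^{j+1}$. Then, as $A,N\to\infty$,
$$\sum_{n,h}\Phi\big((g(n+\omega\cdot h)\Gamma)_\omega\big)=q^{-j-1}\operatorname{vol}(P)\int\Phi\,d\mu_j+o(N^{j+1}).$$
Cubes are translation invariant, so they satisfy the flag condition in the corrected version of [GT10].

**Lemma 6.1.** There is $C=C(s,\eta)$ such that, for all $M_0$ and $\delta$, some $A=A(M_0,\delta)$ has the following property. Let $N\ge A$. Let $u:[N]\to[-1,1]$ be an $(A,N)$-irrational virtual nilsequence of complexity at most $M_0$, with $\|u\|_{U^{s+1}[N]}\ge\delta/4$. Then $\mathbb E_{[N]}u\chi\ge\delta^C$ for some real 1-bounded nilsequence $\chi$ of size at most $A$ and dimension at most $C\log^{s-1+\eta}(2/\delta)$.

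*Proof.* Let $C$ be large, and suppose there are counterexamples $u_i$ with $A_i,N_i\to\infty$. Up to isomorphism, there are only finitely many nilmanifolds of bounded dimension and complexity. So we may assume that $X=G/\Gamma$ and $q$ are fixed. By truncation and Arzelà–Ascoli, we may assume that the functions $F_i$ converge uniformly to some
$$F:X\times\mathbb Z/q\mathbb Z\times[0,1]\to[-1,1].$$
Extend $F$ by zero in the last variable. Applying the counting lemma on small boxes and residue classes shows that the integral of $F^{[s+1]}$ over cubes in $X\times\mathbb Z/q\mathbb Z\times\mathbb R$ is $\gg\delta^{2^{s+1}}$.

Give $(\mathbb R/\mathbb Z)^2$ the degree one filtration. Define $\tilde F$ on $X\times(\mathbb R/\mathbb Z)^2$ by
$$\tilde F\Big(x,\frac{a+\theta}q,\frac t{10}\Big)=F(x,a,t)\qquad\big(0\le\theta<\tfrac1{10},\ 0\le t\le1\big),$$
and $\tilde F=0$ elsewhere. On these ranges, the maps $(a,\theta)\mapsto(a+\theta)/q$ and $t\mapsto t/10$ are Freiman isomorphisms onto their images. The first preserves measure when $\mathbb Z/q\mathbb Z$ has total mass one. So the cube integrals of $\tilde F$ and $F$ differ by a positive factor depending only on $s$.

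Apply Proposition 5.2 to $\tilde F$, and intersect the resulting subgroup with $G$. Passing to a smaller subgroup cannot decrease the norm of the projection. We obtain a connected normal subgroup $H\subseteq G$ of codimension $O(\log^{s-1+\eta}(2/\delta))$ with $\|\mathsf E_HF\|_2\ge\delta^{O(1)}$.

Let $J=\overline{H\Gamma}$. Its identity component $J^0$ is normalised by $\Gamma$, hence by $G$, since $\Gamma$ is Zariski dense. Also $J=J^0\Gamma$. Thus $G/J$, with the quotient filtration, is a nilmanifold of dimension at most $\dim(G/H)$.

The lift of $\mathsf E_HF$ to $G$ is right-invariant under $H\Gamma$, and hence under $J$. So $\mathsf E_HF$ descends to $G/J\times\mathbb Z/q\mathbb Z\times[0,1]$. Approximate it in $L^2$ by a smooth $[-1,1]$-valued function $F'$ vanishing near $t=0$ and $t=1$. Then $\int FF'\ge\delta^{O(1)}$.

Extend $F'$ to a smooth 1-bounded real function on $G/J\times(\mathbb R/\mathbb Z)^2$, identifying $a$ with $a/q$. The nilsequences
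$$\chi_i(n)=F'(g_i(n)J,\ n/q,\ n/N_i)$$
have size bounded independently of $i$. By the counting lemma with $j=0$, we have $\mathbb Eu_i\chi_i\to\int FF'$. The implied constants above depend only on $s$ and $\eta$, so this is a contradiction. ∎

*Proof of Theorem 2.* One of the real and imaginary parts of $f$, say $f_1$, has Gowers norm at least $\delta/2$. Apply the regularity lemma to $f_1$ with the following choices.

Take $\epsilon\le\delta^C/4$ so small that $\|f_{\rm sml}\|_{U^{s+1}[N]}\le\delta/8$. This is possible by Lemma 2.1. Take $\mathcal F(M_0)\ge\max(A(M_0,\delta),8/\delta)$. By (II), we may also take $\mathcal F$ so large that $f_{\rm unf}$ has correlation at most $\delta^C/4$ with every nilsequence of size at most $A(M_0,\delta)$. Then $M_0$ and $A=A(M_0,\delta)$ are $O_{s,\eta,\delta}(1)$.

If $N\ge A$, Lemma 6.1 gives $\chi$ with $\mathbb Ef_1\chi\ge\delta^C/2$. Since $\chi$ is real, $|\mathbb Ef\chi|\ge\delta^C/2$.

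If $N<A$, then $f$ itself is a 1-bounded $2A$-Lipschitz function of $n/N\in\mathbb R/\mathbb Z$. Its correlation with itself is $\mathbb E|f|^2\ge\delta^{O(1)}$, by Lemma 2.1. ∎

## 7. Proof of Theorem 3

Fix admissible parameters $(d,M,K,\varepsilon)$, and write $e(x)=e^{2\pi ix}$.

**Lemma 7.1.** For $\gamma>0$, the 1-bounded nilsequences on $[N]$ with parameters $d,M,K$ have a $\gamma$-net in the supremum norm of cardinality $O_{d,M,K,\gamma}(N^{s(s+1)d})$.

*Proof.* There are finitely many nilmanifolds, and on each the possible functions $F$ form a compact set. We may take $g$ in a fixed bounded fundamental domain for $P_1(G)/P_1(\Gamma)$, which has dimension at most $(s+1)d$. If $z\in P_1(G)$ has coordinates at most $\tau$ in modulus, then $|\psi(z(n))|_\infty\ll\tau N^s$ on $[N]$. So it suffices to specify $g$ to accuracy $c(d,M,K,\gamma)N^{-s}$. ∎

**(a)** The Gowers norm of $1_{[\alpha N]}$ tends to $\alpha^{(s+2)/2^{s+1}}$ as $N\to\infty$. Its correlation with any 1-bounded function is at most $\alpha$. Let $\alpha$ decrease to $\delta^{2^{s+1}/(s+2)}$.

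**(b)** Let $R$ be a large prime and $N=(2R)^r$. Let $B$ be the set of integers $1+\sum_{i\le r}x_i(2R)^{i-1}$ with $0\le x_i<R$. For each homogeneous multilinear polynomial $P$ of degree $s$ in $r$ variables over $\mathbb F_R$, put $f_P=e(P(x)/R)$ on $B$, and $f_P=0$ elsewhere.

The digit map is a Freiman isomorphism, so
$$\|f_P\|_{U^{s+1}[N]}=\|1_B\|_{U^{s+1}[N]}\gg2^{-r}.$$
This is at least $\delta$ for some $r\gg\log(1/\delta)$.

For $P\ne P'$ we have $|\mathbb Ef_P\overline{f_{P'}}|\le s/R$. To see this, sum over a variable occurring in $P-P'$ and apply the Schwartz–Zippel lemma to its coefficient. By Cauchy–Schwarz, when $R$ is large, a 1-bounded function has correlation at least $\varepsilon/2$ with at most $8\varepsilon^{-2}$ of the $f_P$.

Lemma 7.1 with $\gamma=\varepsilon/2$ now gives $R^{\binom rs}\ll R^{rs(s+1)d}$, with a constant independent of $R$. Hence
$$d\ge\frac1{rs(s+1)}\binom rs\gg\log^{s-1}(1/\delta).$$

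**(c)** Split $[N]$, where $N=qR$, into $q$ intervals of length $R$. On the $a$th interval put $f(n)=e(b_an/R)$, with the $b_a\in\mathbb Z/R\mathbb Z$ independent and uniform.

Each cube contributes either $0$ or $1$ in expectation, and cubes inside one interval contribute $1$. So $\mathbb E\|f\|^{2^{s+1}}_{U^{s+1}[N]}\gg q^{-s-1}$. For a suitable $q\asymp\delta^{-2^{s+1}/(s+1)}$, the norm is therefore at least $\delta$ with probability at least $\delta^{2^{s+1}}$.

Fix a 1-bounded function $u$. By Parseval's identity, $f$ has correlation at least $1/q$ with $u$ on a given interval with probability at most $q^2/R$. The probability that this happens on at least $t=s(s+1)d+1$ intervals is $O_{q,t}(R^{-t})$.

Take a union bound over the net of Lemma 7.1 with $\gamma=1/q$, and let $R\to\infty$. Some $f$ of norm at least $\delta$ then has correlation at most $(t+2)/q$ with every permitted nilsequence. Since $d\gg1$ by (b), we get $\varepsilon\ll d/q$, as required. ∎
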